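\documentclass[oneside,leqno,12pt]{article}
\usepackage{latexsym,amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{proof}{\noindent\textbf{Proof.}}{\hfill$\Box$\par\medskip}

\def\gg{\mathfrak{g}}
\def\ga{\mathfrak{a}}
\def\gf{\mathfrak{f}}
\def\gh{\mathfrak{h}}
\def\gk{\mathfrak{k}}
\def\gm{\mathfrak{m}}
\def\gs{\mathfrak{s}}
\def\C{\mathbb{C}}
\def\gl{\mathrm{gl}}
\def\sl{\mathrm{sl}}
\def\so{\mathrm{so}}
\def\sp{\mathrm{sp}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title{Simple Lie algebras with a non--dense coadjoint orbit are finitary or of Cartan type}
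\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the simple complex Lie algebras of at most countable dimension which have a non--zero coadjoint orbit that is not Zariski dense or, equivalently, whose enveloping algebra has a non--zero ideal with non--zero associated variety. They are the finite--dimensional ones, $\sl(\infty)$, $\so(\infty)$, $\sp(\infty)$, and the Lie algebras of Cartan type in finitely or infinitely many variables. No local finiteness, grading or growth condition is imposed. The main step extends Cartan's classification of primitive Lie algebras of vector fields to infinitely many variables.

Key words (2020 MSC): 17B65, 17B66, 17B35 and 17B63.
\end{abstract}

\section*{Introduction}
Lie's problem of describing the primitive Lie algebras of vector fields in finitely many variables leads to two classical lists: E.~Dynkin's maximal subalgebras of simple finite--dimensional Lie algebras, see \cite{Dy}, and \'E.~Cartan's four infinite--dimensional series, \cite{C}. I.~Dimitrov and I.~Penkov, \cite{DP}, found the analogue of Dynkin's list for the finitary Lie algebras $\sl(\infty)$, $\so(\infty)$, and $\sp(\infty)$. Later I.~Penkov and A.~Petukhov, \cite{PP}, explained what sets these three Lie algebras apart. Among the infinite--dimensional unions of simple finite--dimensional Lie algebras, only they have a non--zero coadjoint orbit which is not Zariski dense. Outside this class, Poisson ideals and ideals of enveloping algebras have been studied for particular families, see for instance \cite{PS} and \cite{BiS}. Our goal is to find all simple Lie algebras with such an orbit, assuming only that the dimension is at most countable.

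We approach the question through Lie's problem in infinitely many variables. Let a simple Lie algebra $\gg$ act non--trivially by derivations on a field $K$, of any transcendence degree. The generic stabilizer of the action is the kernel of the map $K\otimes\gg\to\Der K$. Theorem \ref{th1} shows that if this kernel is non--zero, then one of the following holds:
\begin{itemize}
\item $\gg$ is finite--dimensional;
\item $\gg$ is isomorphic to $\sl(\infty)$, $\so(\infty)$, or $\sp(\infty)$;
\item $\gg$ is dense in one of Cartan's Lie algebras of formal vector fields;
\item $\gg$ is of general, special, Hamiltonian, or contact type in infinitely many variables.
\end{itemize}
Finitary Lie algebras enter because a generic stabilizer always acts on the tangent space by operators of finite rank, however far $\gg$ itself is from being finitary. For $\gg=\sl(\infty)$, the codimension one stabilizers of \cite{DP}, which have no counterpart in Dynkin's list, appear as generic stabilizers. Besides this observation, the proof uses the filtration of B.~Weisfeiler, \cite{W}, and theorems of A.~Baranov and H.~Strade, \cite{BS}, and of M.~Bre\v sar and A.~Fern\'andez L\'opez, \cite{BF}. A different way of recognizing Cartan type in finitely many variables, by polynomial identities, is due to Yu.~Razmyslov, \cite{R}.

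In the last section we prove our main result, Theorem \ref{th2}: a simple Lie algebra belongs to the above list if and only if it has a non--dense non--zero coadjoint orbit, and if and only if its enveloping algebra has a non--zero ideal with non--zero associated variety. We also show that the augmentation ideal is the only non--zero proper ideal of $U(\gg)$ precisely when $U(\gg)$ acts faithfully on the adjoint module. As in Cartan's theorem, the last two items of the list describe the local structure of $\gg$ and not its isomorphism class.

\section{General preliminaries}
Throughout, $\gg$ is a simple complex Lie algebra of at most countable dimension, and $\otimes$ means $\otimes_\C$. By Schur's lemma in countable dimension the centroid of $\gg$ is $\C$. Hence $\gg_K:=K\otimes\gg$ is simple for every field $K\supset\C$. We use the Nullstellensatz for commutative $\C$--algebras of at most countable dimension: an element killed by all homomorphisms to $\C$ is nilpotent.

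For non--degenerately paired spaces $E$, $E_*$ we write $\gl(E,E_*)$ for their tensor product, viewed as a Lie algebra of operators on $E$, and $\sl(E,E_*)$ for its traceless part. For a non--degenerate symmetric or skew form on $E$, the Lie algebra $\so(E)$ or $\sp(E)$ consists of the operators of finite rank which preserve the form; here $E_*\cong E$. In countable dimension $E$ and $E_*$ have dual bases, \cite{M}, and a symplectic space has a symplectic basis.

Let $W(n)$, $S(n)$, and $H(2n)$ be the Lie algebras of all, of divergence free, and of Hamiltonian polynomial vector fields. A vector field with homogeneous coefficients of degree $j+1$ has degree $j$. For $n\geq3$ these Lie algebras are generated by their components of degree at most $1$. The $\sp(2n)$--module $H(2n)_1$ is simple. The $\sl(n)$--module $W(n)_1$ is the sum of two non--isomorphic simple modules, namely $S(n)_1$ and the space of linear multiples of the Euler field. We denote the unions over $n$ by $W(\infty)$, $S(\infty)$, and $H(\infty)$. Finally, $P(\infty)$ is $\C[p_1,q_1,p_2,q_2,\dots]$ with the standard Poisson bracket. It is the extension of $H(\infty)$ by a one--dimensional center of degree $-2$.

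We rely on three known results.

\begin{theo}\label{known}$\phantom{x}$
\begin{itemize}
\item[\rm(i)] {\rm(\cite[Theorem 1.3]{BS})} Over an algebraically closed field of characteristic $0$, an irreducible Lie algebra of finite rank operators on an infinite--dimensional space $E$ has the form $\gl(E,E_*)$, $\sl(E,E_*)$, $\so(E)$, or $\sp(E)$.
\item[\rm(ii)] {\rm(\cite{BF}, \cite{Ba})} If $\dim\gg=\infty$ and the square of some derivation of $\gg$ has finite non--zero rank, then $\gg$ is finitary, and hence is isomorphic to $\sl(\infty)$, $\so(\infty)$, or $\sp(\infty)$.
\item[\rm(iii)] {\rm(\cite{C}, \cite{W}, \cite{G})} If $\dim\gg=\infty$ and $\gg$ has a proper subalgebra of finite codimension, then $\gg$ embeds densely into the Lie algebra of all, of divergence free, of Hamiltonian, or of contact formal vector fields in finitely many variables.
\end{itemize}
\end{theo}

\section{Stable subalgebras}
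A \emph{$\gg$--field} is a field $K\supset\C$ together with a homomorphism $\gg\to\Der_\C K$. Put $L:=\gg_K$. An element $l=\sum c_j\otimes y_j$ of $L$ defines the derivation $\hat l:=\sum c_jy_j$ of $K$. The \emph{generic stabilizer} is
\[
\gh(K):=\{l\in L\,|\,\hat l=0\}.
\]
It is different from $L$ exactly when the action is non--trivial, and then $\gg\subset\Der_\C K$.

For $y\in\gg$ set
\[
\nabla_y(a\otimes x):=y(a)\otimes x+a\otimes[y,x].
\]
This is a $\C$--linear derivation of $L$. We call a $K$--subspace of $L$ \emph{stable} if all $\nabla_y$ preserve it. Since $\widehat{\nabla_yl}=[y,\hat l]$, the subspace $\gh(K)$ is stable.

\begin{lemma}\label{stable}
Let $D\subset L$ be a stable subspace.
\begin{itemize}
\item[\rm(i)] If $D\neq L$, then $D\cap\gg=0$. Thus the union of a chain of proper stable subspaces is proper.
\item[\rm(ii)] If $n=\sum a_i\otimes x_i\in D$ and $l\in L$, then
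\begin{equation}\label{basic}
[l,n]\equiv-\sum\hat l(a_i)\otimes x_i\pmod D.
\end{equation}
In particular, the image of $[L,n]$ in $L/D$ is finite--dimensional, $[\gh(K),D]\subset D$, and $\gh(K)$ is a subalgebra.
\item[\rm(iii)] $K^D:=\{a\in K\,|\,\hat d(a)=0\text{ for all }d\in D\}$ is a $\gg$--subfield, algebraically closed in $K$, and $K\gh(K^D)$ is a stable subalgebra of $L$ containing $D$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i) note that $D\cap\gg$ is an ideal of $\gg$. For (ii) write $l=\sum c_j\otimes y_j$. Then $D$ contains $\sum c_j\nabla_{y_j}n=[l,n]+\sum\hat l(a_i)\otimes x_i$.

In (iii), $K^D$ is a field of constants, so it is algebraically closed in $K$. It is preserved by $\gg$ because $\hat d(y(a))=y(\hat d(a))-\widehat{\nabla_yd}(a)$. The condition $\hat l(K^D)=0$ is a system of linear equations on $l$ with coefficients in $K^D$. Its space of solutions is therefore $K\gh(K^D)$, and it contains $D$. Extension of scalars takes stable subalgebras to stable subalgebras.
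\end{proof}

\begin{prop}\label{maximal}
If $0\neq\gh(K)\neq\gg_K$ for some $\gg$--field $K$, then $K$ can be chosen algebraically closed and such that $\gh(K)$ is non--zero and maximal among the proper stable subalgebras of $\gg_K$.
\end{prop}
\begin{proof}
Derivations extend uniquely to the algebraic closure, so we may assume that $K$ is algebraically closed. By Lemma \ref{stable}(i), $\gh(K)$ lies in a maximal proper stable subalgebra $\gm$. Put $K':=K^\gm$.

Choose a basis of $\gg$ and a part of it which is a basis of $L/\gm$. Then $\gm$ is spanned by elements $x_0+\sum_{i\geq1}a_i\otimes x_i$, where $x_0\in\gg$ and the other $x_i$ belong to that part. Formula (\ref{basic}) with $l\in\gm$ gives $a_i\in K'$. Hence $\gm=K\gm'$ for $\gm':=\gm\cap\gg_{K'}$. The action on $K'$ is non--trivial, since otherwise $\gm'$ would be a non--zero proper ideal of $\gg_{K'}$. So $K\gh(K')$ is proper, and it equals $\gm$ by Lemma \ref{stable}(iii). Consequently $\gh(K')=\gm'$, and $K'$ has the required properties.
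\end{proof}

\section{The isotropy representation}
Fix $K$ as in Proposition \ref{maximal}, and put $\gm:=\gh(K)$ and $T:=L/\gm$. Thus $T$ is the $K$--span of $\gg$ in $\Der_\C K$. The operators $\nabla_y$ act on $T$. By Lemma \ref{stable}(ii), $\gm$ acts on $T$ by operators of finite rank, and each stable subspace of $T$ is an $\gm$--submodule. A module on which a Lie algebra acts by operators of finite rank may have zero socle. The next two propositions exclude this for $T$.

\begin{prop}\label{minimal}
$T$ has a minimal non--zero stable subspace $V$, and $\gm V\neq0$.
\end{prop}
\begin{proof}
As $\gm\neq0$, there is a non--zero $n=x_0+\sum_{i=1}^ra_i\otimes x_i\in\gm$ such that $x_0,\dots,x_r\in\gg$ and $x_1,\dots,x_r$ are linearly independent in $T$. We claim that $nV\neq0$ for every non--zero stable subspace $V\subset T$. Assume that $nV=0$ and let $D\subset L$ be the preimage of $V$. By (\ref{basic}), applied to $n\in\gm$ and $l\in D$, all $a_i$ lie in $K^D$. By Lemma \ref{stable}(iii) and the maximality of $\gm$, the action of $\gg$ on $K^D$ is trivial. But then $\gm\cap\gg_{K^D}$ is a proper ideal of $\gg_{K^D}$ containing $n$, a contradiction.

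It follows that every non--zero stable subspace meets the finite--dimensional space $nT$ non--trivially. Choose one for which the intersection has least dimension, and let $V$ be the stable subspace generated by this intersection. Any non--zero stable subspace of $V$ contains the same intersection, hence equals $V$.
\end{proof}

\begin{prop}\label{isotypic}
$V$ is a direct sum of finitely many copies of a simple $\gm$--module $E$.
\end{prop}
\begin{proof}
Let $B\neq0$ be the $K$--span of the non--empty products of the operators by which $\gm$ acts on $V$. It consists of operators of finite rank, and $[\nabla_y,B]\subset B$. For any $K$--linear operator $b$ of finite rank we have $\tr[\nabla_y,b]=y(\tr b)$, as one checks in rank one. Therefore the ideal
\[
N:=\{b\in B\,|\,\tr(bB)=0\}
\]
satisfies $[\nabla_y,N]\subset N$. We first prove that $N=0$; this is in the spirit of Posner's work on differentiably simple rings, \cite{Po}.

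Each $b\in N$ is nilpotent, since $\tr b^j=0$ for $j\geq2$. The algebra $Kb+bB\subset N$ thus acts on the finite--dimensional space $bV$ by strictly triangular matrices in some basis. We conclude that
\begin{equation}\label{nil}
\text{a product in $B$ is zero if it has more than $\rk b$ factors equal to $b\in N$.}
\end{equation}
Assume that $N\neq0$. By minimality, $NV=V$, and $V$ is spanned over $K$ by the vectors $\nabla_{y_1}\cdots\nabla_{y_j}v$, $j\geq 0$, for any fixed $v\neq0$. Hence $v=\Theta v$ for a finite sum $\Theta=\sum b_iD_i$, where $b_i\in N$ and each $D_i$ is a product of at most $q$ operators $\nabla_y$. Expand $\Theta^k$ and move all $\nabla_y$ to the right. Every resulting term begins with a product of $k$ iterated commutators of the $b_i$ with the $\nabla_y$ occurring in $\Theta$, and at most $kq$ commutators are taken altogether. At least $k/2$ of these $k$ factors involve at most $2q$ commutators each, and so belong to a finite subset of $N$ independent of $k$. By (\ref{nil}), $\Theta^k=0$ for large $k$. This contradicts $v=\Theta^kv$.

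So the trace form of $B$ is non--degenerate. In particular $B$ contains a non--nilpotent element, and hence a non--zero idempotent. Let $e$ be one of least rank. The finite--dimensional algebra $eBe$ has non--degenerate trace form and no idempotents besides $0$ and $e$, so $eBe=Ke$. The $B$--module $E:=Be$ is simple: if $0\neq b\in Be$ and $\tr(cb)\neq0$, then $ecb$ is a non--zero multiple of $e$. The ideal $BeB$ equals its square and is therefore preserved by each $[\nabla_y,\cdot\,]$. Hence $V=BeV$. As $\dim eV<\infty$, the module $V$ is a finite sum of quotients of $E$.
\end{proof}

\section{Simple Lie algebras with non--zero generic stabilizer}
Let $X$ be one of the graded Lie algebras $W(\infty)$, $S(\infty)$, $H(\infty)$, $P(\infty)$. We say that $\gg$ is \emph{of Cartan type $X$} if, for some $\gg$--field $K$, there is a Lie algebra filtration by stable subspaces
\[
\gg_K=L_{-2}\supset L_{-1}\supset L_0\supset L_1\supset\dots,\qquad L_0=\gh(K),\qquad\bigcap_jL_j=0,
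\]
whose associated graded Lie algebra is isomorphic to $K\otimes X$. In geometric terms, $\gg$ is a Lie algebra of vector fields, and $X$ describes the leading terms of their Taylor expansions at the generic point. For $X=P(\infty)$ the hyperplane $L_{-1}/L_0$ of the tangent space is an invariant contact structure.

\begin{theo}\label{th1}
There is a $\gg$--field $K$ with $0\neq\gh(K)\neq\gg_K$ if and only if one of the following four mutually exclusive statements holds:
\begin{itemize}
\item[\rm(a)] $\gg$ is finite--dimensional;
\item[\rm(b)] $\gg$ is isomorphic to $\sl(\infty)$, $\so(\infty)$, or $\sp(\infty)$;
\item[\rm(c)] $\gg$ is infinite--dimensional and has a proper subalgebra of finite codimension, so that Theorem {\rm\ref{known}(iii)} applies;
\item[\rm(d)] $\gg$ is of Cartan type $W(\infty)$, $S(\infty)$, $H(\infty)$, or $P(\infty)$.
\end{itemize}
\end{theo}
\begin{proof}
Assume that such a field exists, and use the notation of the previous section.

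Suppose first that $\dim T<\infty$, and let $x_1,\dots,x_n\in\gg$ be a basis of $T$. The coordinates of the elements of $\gg$ in this basis generate a $\C$--subalgebra $R\subset K$ of at most countable dimension. We have $R\otimes\gg=\gm_R\oplus Rx_1\oplus\dots\oplus Rx_n$, where $\gm_R:=\gm\cap(R\otimes\gg)$. A homomorphism $R\to\C$ takes $\gm_R$ to a subalgebra of $\gg$ of codimension $n$. So (a) or (c) holds. From now on $\dim T=\infty$.

\medskip
\noindent\emph{Step 1: the filtration.} Put $L_0:=\gm$, let $L_{-1}$ be the preimage of $V$, and define the Weisfeiler filtration by
\[
L_{j-1}:=L_j+[L_{-1},L_j]\ \ (j<0),\qquad L_{j+1}:=\{x\in L_j\,|\,[x,L_{-1}]\subset L_j\}\ \ (j\geq0).
\]
All $L_j$ are stable and $[L_i,L_j]\subset L_{i+j}$. Their union is $L$ by the maximality of $\gm$, so $L_{-d}=L$ for some $d$ by Lemma \ref{stable}(i). Their intersection is a proper ideal of $L$, hence zero.

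Let $G=\oplus_j G_j$, where $G_j:=L_j/L_{j+1}$. The negative part of $G$ is generated by $G_{-1}=V\cong E^{\oplus r}$, and no non--zero element of $G_j$, $j\geq0$, commutes with $V$. Since $d<\infty$ and $\dim T=\infty$, the space $E$ is infinite--dimensional. By Theorem \ref{known}(i), $G_0$ is $\gl(E,E_*)$, $\sl(E,E_*)$, $\so(E)$, or $\sp(E)$. Let $\gs$ be the simple Lie algebra $[G_0,G_0]$. Lemma \ref{stable}(ii), applied to $D=L_j$, shows that
\begin{equation}\label{finite}
\ad x:V\to G_{j-1}\quad\text{has finite rank for every $j$ and every $x\in G_j$.}
\end{equation}

\medskip
\noindent\emph{Step 2: $G_{-2}$ is central.} Choose a standard decomposition $E=Kv_+\oplus Kv_-\oplus E'$, in which $v_+,v_-$ is a hyperbolic pair if there is a form. There is $h\in\gs$ with $hv_\pm=\pm v_\pm$ and $hE'=0$. There is also a subalgebra $\gs'\subset\gs$ which kills $v_\pm$ and acts irreducibly on $E'$.

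Let $\lambda:E\times E\to G_{-2}$ be the bracket between two of the $r$ copies of $E$, possibly the same copy. The map $\lambda(v_\pm,\cdot\,):E'\to G_{-2}$ is $\gs'$--equivariant and has finite rank by (\ref{finite}). Hence it is zero, and likewise $\lambda(E',v_\pm)=0$. Choose $s\in\gs$ and $w\in E'$ with $sv_+=0$ and $sw=v_+$. Then $\lambda(v_+,v_+)=s\lambda(v_+,w)=0$, and in the same way $\lambda(v_-,v_-)=0$. It follows that $h$ acts trivially on $G_{-2}$, and then so does the simple Lie algebra $\gs$.

Thus each $\lambda$ is an $\gs$--invariant bilinear map. If $\gs=\sl(E,E_*)$, this forces $G_{-2}=0$. Otherwise $\lambda$ is the defining form of $E$ times an element of $G_{-2}$. That form is non--zero on each subspace of finite codimension. So in all cases $G_{-2}=[V',V']$ for every $V'\subset V$ of finite codimension. Taking for $V'$ the kernels of the maps (\ref{finite}), we find that $G_{-2}$ is central in $G$. In particular $G_{-3}=0$ and $L=L_{-2}$.

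\medskip
\noindent\emph{Step 3: the case $G_1=0$.} Here $G_j=0$ for all $j\geq1$, so $L_1=0$ and $\gm=G_0$. Let $e,h,f$ now be the $\sl(2)$--triple of a long root of $\gs$. The eigenvalues of $h$ on $G_{-2}\oplus G_{-1}$ lie in $\{0,\pm1\}$. Its only other eigenvalues on $G_0$ are $\pm2$, with eigenspaces $Ke$ and $Kf$. Decomposing $L$ into generalized eigenspaces of $\ad h$, we see that $(\ad e)^2$ has rank one on $L$.

Write $e=\sum a_i\otimes x_i$. The vanishing of all $2\times2$ minors of $(\ad e)^2$ and the non--vanishing of one of its entries are polynomial conditions, with complex coefficients, on the finitely many $a_i$. By the Nullstellensatz they can be met by complex numbers. Theorem \ref{known}(ii) now gives (b).

\medskip
\noindent\emph{Step 4: the case $G_1\neq0$.} An element $x\in G_j$, $j\geq0$, is determined by the multilinear map
\[
x(v_0,\dots,v_j):=[\dots[x,v_0],\dots,v_j]\in V .
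\]
This map is symmetric because $G_{-2}$ is central, and in each argument it is given by an element of $G_0$.

Let $0\neq x\in G_1$. If $v$ and $w$ lie in different copies of $E$, then $x(v,w)$ lies in both copies and is zero. As $G_0$ is faithful on each copy, $r\geq2$ would give $x=0$. So $V=E$. If $G_0=\so(E)$, the trilinear form $(x(u,v),w)$ is symmetric in $u,v$ and skew in $v,w$, which again gives $x=0$. Hence $G_0$ is $\gl(E,E_*)$, $\sl(E,E_*)$, or $\sp(E)$.

By (\ref{finite}) and symmetry, the map attached to $x\in G_j$ factors through a finite--dimensional quotient of $E$. Since it belongs to $G_0$ in each argument, it is an element of $\Sym^{j+1}(E_*)\otimes_KE$. The standard realization of a graded Lie algebra of depth one by vector fields is therefore an embedding
\[
G/G_{-2}\subset K\otimes W(\infty).
\]
For the rest of this step we omit ``$K\otimes$''.

If $G_0=\sp(E)$, the image lies in $H(\infty)$. It contains the components of degree at most $1$ because $H(\infty)_1$ is simple, so it equals $H(\infty)$. By Step 2, $G\cong H(\infty)$ or $G\cong P(\infty)$.

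Let $\gs=\sl(E,E_*)$, so that $G_{-2}=0$. A non--zero element of $W(n)_1$ is not a multiple of the Euler field of $W(m)$ for any $m>n$. Hence $G_1\supset S(\infty)_1$ and $G\supset S(\infty)$. The $\gs$--module $W(\infty)_1/S(\infty)_1\cong E_*$ is simple, so $G_1\neq S(\infty)_1$ implies $G=W(\infty)$. If $G_1=S(\infty)_1$, then $G_j=S(\infty)_j$ for all $j\geq1$, since divergence commutes with partial derivatives. To obtain (d) we must show that $G_0=\gs$ in this case.

Assume that $G_0=\gl(E,E_*)$, and let $\gk\subset L_0$ be the preimage of $\gs$. We have $[L,L_1]\subset\gk$. So $M:=L/\gk$ is an $\gs$--module, an extension of $E$ by the trivial module $K=L_0/\gk$. Over each $\sl(n)\subset\gs$ it is locally finite, hence semisimple. Therefore $M=K\oplus\gs M$ and $\gs M\cong E$. Let $\chi:L\to K$ be the projection to the first summand. Since $\chi([\gk,L])=0$, the form $\chi([x,y])$ descends to an $\gs$--invariant skew form on $K\oplus E$. Any such form is zero. Thus $\chi$ vanishes on $[L,L]=L$, which is absurd.

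\medskip
Conversely, in case (a) take for $K$ the field of rational functions on the flag variety, and in case (c) the fraction field of the ring of formal power series. In case (b) take the fraction field of the symmetric algebra of the natural module. A standard subalgebra $\sl(n)$ moves at most $2n$ of the variables, so $\gh(K)\neq0$. In case (d), $K$ is given by the definition.

It remains to separate (b), (c), and (d). Vector fields in finitely many variables satisfy a non--trivial multilinear Lie identity. No such identity holds in cases (b) and (d), since $\gg$, respectively $\gr\gg_K$, contains $\sl(n)$ for all $n$. In case (b) $\gg$ is locally finite. In case (d) it is not, because $X$ is not.
\end{proof}

\noindent\textbf{Example 1.} Let $\gg=\sl(E,E_*)\cong\sl(\infty)$, and let $K$ be the fraction field of $\Sym(E)$. The kernel $W$ of the multiplication map $K\otimes E\to K$ has codimension one, and its annihilator in $K\otimes E_*$ is zero. The generic stabilizer consists of the operators with image in $W$, and this is the stabilizer of $W$. So $\gh(K)$ is, over $K$, the maximal subalgebra of case (iib) in \cite[Theorem 5.1]{DP}.

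\medskip
\noindent\textbf{Example 2.} All four graded Lie algebras in (d) occur. Let $R$ be the polynomial ring in countably many variables, $K$ its fraction field, and $Q$ the kernel of the multiplication map $K\otimes R\to K$. For $\gg=W(\infty)$, $S(\infty)$, or $H(\infty)$, let $L_j$, $j\geq 0$, consist of the vector fields in $\gg_K$ with coefficients in $Q^{j+1}$. These subspaces are stable, and a translation of the variables shows that $\gr\gg_K\cong K\otimes\gg$.

Now let $\gg=R=\C[z,p_1,q_1,p_2,q_2,\dots]$ be the union of the polynomial contact Lie algebras. Its bracket is
\[
[f,g]=\{f,g\}+\Delta(f)\,\partial_zg-\partial_zf\,\Delta(g),\qquad\Delta:=2-\sum(p_i\partial_{p_i}+q_i\partial_{q_i}),
\]
and $f$ acts on $K$ as the derivation $[f,\cdot\,]+2\partial_zf$. The subspaces $L_j:=Q^{j+2}$ are stable, and $L_0=\gh(K)$. The bracket induces a skew form on $Q/Q^2$ which is the standard one on the $dp_i$ and $dq_i$, and for which $(dz,dp_i)=p_i\neq0$ for all $i$. This form is non--degenerate, so $\gg$ is of type $P(\infty)$.

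\section{Coadjoint orbits and ideals of the enveloping algebra}
Let $U$ be the enveloping algebra of $\gg$, with its standard filtration $\{U_k\}$. The \emph{associated variety} $\Var I\subset\gg^*$ of a two--sided ideal $I\subset U$ is the zero set of the Poisson ideal $\gr I\subset\Sym(\gg)$. By the Nullstellensatz,
\begin{equation}\label{var}
\Var I\subset\{0\}\quad\Longleftrightarrow\quad\text{each $x\in\gg$ has a power in $\gr I$.}
\end{equation}
For $f\in\gg^*$ let $J(f)$ be the largest Poisson ideal which vanishes at $f$. It is prime, \cite[3.3.2]{Di}. When $\dim\gg<\infty$ it is the ideal of the coadjoint orbit of $f$. In general we take it as the definition of the closure of this orbit, and call the orbit \emph{dense} if $J(f)=0$.

We write $u\cdot y$ for the adjoint action of $U$ on $\gg$, and $\Ann\gg$ for its kernel. Let $\gf$ be the free Lie algebra on a finite set $Z$ of variables. The enveloping algebra of the free product $\gg*\gf$ is $U\langle Z\rangle:=U*\C\langle Z\rangle$. A \emph{generalized identity} of $\gg$ is a non--zero element of some $\gg*\gf$ which vanishes under all substitutions $Z\to\gg$.

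\begin{lemma}\label{free}
If $\Ann\gg=0$, then no non--zero element of $U\langle Z\rangle$ vanishes in $U$ under all substitutions $Z\to\gg$.
\end{lemma}
\begin{proof}
Clearly $\dim\gg=\infty$. No non--zero $u\in U$ has finite rank on $\gg$, for it would be an algebraic element of the domain $U$, hence a scalar.

For $k\geq1$ consider the map
\[
\Phi_k:(U^{\otimes(k+1)})^{\oplus k}\to\Hom(\gg,U^{\otimes k})
\]
which on the $i$--th summand replaces the factors $a\otimes b$ in positions $i,i+1$ by $ayb$, where $y\in\gg$ is the argument. We claim that $\Phi_k$ is injective. In Sweedler's notation $ayb=\sum(a_{(1)}\cdot y)a_{(2)}b$, and the map $a\otimes b\mapsto\sum a_{(1)}\otimes a_{(2)}b$ is bijective. So a non--zero element of the kernel gives a relation
\[
\sum_{i,c}(u_{i,c}\cdot y)^{(i)}\,c=0\quad\text{for all }y\in\gg
\]
in $U^{\otimes k}=U(\gg^{\oplus k})$. Here $(i)$ marks the $i$--th copy of $\gg$, the $u_{i,c}\in U$ are not all zero, and $c$ runs over finitely many PBW monomials in a basis of $C^{\oplus k}$ for some finite--dimensional subspace $C\subset\gg$. Take the symbol of top degree, and differentiate it along any functional on the $i$--th copy of $\gg$ which vanishes on $C$. We get $u_{i,c}\cdot\gg\subset C$ for all $c$ of the largest degree that occurs. This is impossible, and the claim follows.

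By linearization it is enough to prove the lemma for multilinear elements. We show, by induction on $s$ and for all $k$ at once, that a non--zero element of $U\langle Z\rangle^{\otimes k}$ which is multilinear in $z_1,\dots,z_s$ has a non--zero value. The case $s=0$ is trivial. Cutting each monomial at $z_s$ turns the element into a non--zero $k$--tuple of elements of $U\langle Z\rangle^{\otimes(k+1)}$ which are multilinear in $z_1,\dots,z_{s-1}$. By induction this tuple has a non--zero value, and the injectivity of $\Phi_k$ provides a value for $z_s$.
\end{proof}

\begin{lemma}\label{dependent}
For each $m\geq2$ there is a non--zero Lie polynomial $\varphi$ in $m$ variables such that $\varphi(\xi_1,\dots,\xi_m)=0$ whenever the $\xi_i$ are $\C$--linear derivations of a field $K$ and $\xi_m\in K\xi_1+\dots+K\xi_{m-1}$.
\end{lemma}
\begin{proof}
Put $r:=m-1$ and write $\xi_m=\sum_{i\leq r}a_i\xi_i$. The Leibniz rule expands each word of length $n$ in $\xi_1,\dots,\xi_m$, with universal coefficients, into expressions
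\[
w_1(a_{i_1})\cdots w_p(a_{i_p})\,w,\qquad p\leq n,
\]
where $w_1,\dots,w_p,w$ are words in $\xi_1,\dots,\xi_r$ of total length $n$. The factors $w_j(a_{i_j})$ commute. Hence the number of these expressions is at most $(n+1)^r$ times the coefficient of $t^n$ in
\[
(1-rt)^{-1}\prod_{k\geq1}(1-t^k)^{-r^{k+1}}.
\]
This series converges for $0<t<1/r$, so the number is $O((r+\frac12)^n)$. The component of degree $n$ of the free Lie algebra on $m$ generators has dimension asymptotic to $(r+1)^n/n$. For large $n$ it thus contains a non--zero element whose expansion is zero.
\end{proof}

\begin{prop}\label{adjoint}
In cases {\rm(c)} and {\rm(d)} of Theorem {\rm\ref{th1}} we have $\Ann\gg\neq0$ and $\Var(\Ann\gg)\not\subset\{0\}$.
\end{prop}
\begin{proof}
There are an embedding $\gg\subset\Der_\C K$ and $\C$--linearly independent $x_0,\dots,x_r\in\gg$ such that $x_0\in Kx_1+\dots+Kx_r$. Put $m:=(r+1)^2$. For any $z_0,\dots,z_r\in\gg$, the $m$ derivations $[x_i,z_j]$ lie in the $K$--span of the $m-1$ derivations $x_i$ and $[x_i,z_j]$ with $i\geq1$. So one of them is a $K$--linear combination of the others. Substitute them into $\varphi$ in each of the $m$ cyclic orders and multiply the results in $U$. By Lemma \ref{dependent} the product is zero.

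If the $z_j$ are regarded as variables, the same product is a non--zero element of $U\langle Z\rangle$. Indeed, the ideal of $\gg*\gf$ generated by $Z$ is the free Lie algebra on the space $U\otimes\C Z$, so the $[x_i,z_j]$ are free generators of a subalgebra. Lemma \ref{free} now gives $\Ann\gg\neq0$.

Assume that $\Var(\Ann\gg)\subset\{0\}$. In case (d) we have $[L,L_j]\subset L_{j-1}$ for all $j$, because $X_{-2}$ is central. Fix $x\in L_{-1}\setminus L_0$. Inspection of the four graded Lie algebras shows that for each $k\geq1$ there is $y\in L_{k-1}$ with $(\ad x)^ky\notin L_0$. On the other hand $U_{k-1}\cdot y\subset L_0$. By (\ref{var}), $x^k\in K\otimes(U_{k-1}+\Ann\gg)$ for large $k$, and we have a contradiction.

In case (c) let $L_0\subset\gg$ be a proper subalgebra with finite--dimensional complement $C$, and put $L_{j+1}:=\{y\in L_j\,|\,[\gg,y]\subset L_j\}$. These subspaces have finite codimension, and they decrease strictly since $\gg$ is simple. For $y\in L_{k-1}\setminus L_k$, the class of $\ad x_1\cdots\ad x_k(y)$ modulo $L_0$ is a non--zero symmetric function of $x_1,\dots,x_k\in\gg/L_0$. Hence $(\ad x)^ky\notin L_0$ for some $x\in C$. Since $\Sym^k(C)\subset\gr\Ann\gg$ for large $k$, we reach the same contradiction.
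\end{proof}

\begin{theo}\label{th2}
For a simple complex Lie algebra $\gg$ of at most countable dimension the following conditions are equivalent:
\begin{itemize}
\item[\rm(i)] $U$ has a non--zero two--sided ideal $I$ with $\Var I\not\subset\{0\}$;
\item[\rm(ii)] the coadjoint orbit of some non--zero $f\in\gg^*$ is not dense;
\item[\rm(iii)] $\Sym(\gg)$ has a prime Poisson ideal other than $0$ and $\gg\Sym(\gg)$;
\item[\rm(iv)] $\gg$ acts non--trivially on a field with non--zero generic stabilizer;
\item[\rm(v)] $\gg$ is as in {\rm(a)}, {\rm(b)}, {\rm(c)}, or {\rm(d)} of Theorem {\rm\ref{th1}}.
\end{itemize}
\end{theo}
\begin{proof}
If $I\neq0$ and $0\neq f\in\Var I$, then $J(f)\supset\gr I\neq0$. So (i) implies (ii), and the ideal $J(f)$ shows that (ii) implies (iii).

Let $J$ be as in (iii), and let $K$ be the fraction field of $\Sym(\gg)/J$. The Poisson bracket makes $K$ a $\gg$--field, and the action is non--trivial because $[\gg,\gg]=\gg\not\subset J$. Choose a non--zero $p\in J$ of least degree, and write it as a polynomial in linearly independent $x_i\in\gg$. The non--zero partial derivatives of $p$ are not in $J$, so $n:=\sum\frac{\partial p}{\partial x_i}\otimes x_i$ is a non--zero element of $\gg_K$. The derivation $\hat n$ is induced by $\{p,\cdot\,\}$ and is zero. This proves (iv).

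By Theorem \ref{th1}, (iv) implies (v). Finally, assume (v). In case (a) the annihilator of a Verma module satisfies (i). In case (b) such ideals are constructed in \cite{PP}. In cases (c) and (d) we apply Proposition \ref{adjoint}.
\end{proof}

An infinite--dimensional union of simple finite--dimensional Lie algebras is locally finite and satisfies no identity, so it falls under neither (c) nor (d). For such $\gg$ Theorem \ref{th2} reduces to Theorem 3.1 and Corollary 3.2 of \cite{PP}.

\begin{corollary}
Assume that $\gg$ is not in the list of Theorem {\rm\ref{th1}}, and let $I$ be a non--zero ideal of $U$. Then each $x\in\gg$ satisfies $x^k\in U_{k-1}+I$ for some $k$. If $\gg$ is finitely generated, then $U=U_N+I$ for some $N$.
\end{corollary}
\begin{proof}
The first claim follows from Theorem \ref{th2} and (\ref{var}). Let $x_1,\dots,x_r$ generate $\gg$, so that $\gg=[\gg,\gg]=\sum[x_i,\gg]$, and choose $k$ with $x_i^k\in\gr I$ for all $i$. If a derivation $\partial$ preserves an ideal containing $a^k$, then by induction the ideal contains $a^{k-j}(\partial a)^{2j-1}$ for $1\leq j\leq k$. Hence $[x_i,y]^{2k-1}\in\gr I$ for all $y\in\gg$. With $N:=r(2k-2)$ we obtain $x^{N+1}\in\gr I$ for all $x\in\gg$. These powers span $\Sym^{N+1}(\gg)$.
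\end{proof}

\noindent\textbf{Example 3.} Let $A$ be a Weyl algebra and let $\gg$ be the simple Lie algebra $A/\C$. For $x\in A$ one has
\[
(\ad x)^4=4\ad(x)\ad(x^3)-3\ad(x^2)^2 .
\]
So $\Ann\gg$ is non--zero and its associated variety is $\{0\}$. Proposition \ref{adjoint} rules out (c) and (d), and $\gg$ is not locally finite. Therefore every non--zero coadjoint orbit of $\gg$ is dense.

\medskip
Example 3 shows that Lie algebras outside our list may still have non--trivial ideals in $U$. Whether they do is decided by the adjoint module alone.

\begin{theo}\label{th3}
The following conditions are equivalent:
\begin{itemize}
\item[\rm(i)] $\gg U$ is the only non--zero proper two--sided ideal of $U$;
\item[\rm(ii)] $\Ann\gg=0$;
\item[\rm(iii)] $\gg$ has no generalized identity.
\end{itemize}
\end{theo}
\begin{proof}
It is clear that (i) implies (ii), and (ii) implies (iii) by Lemma \ref{free}. Let $I$ be an ideal other than $0$, $\gg U$, and $U$. Then $I\cap\gg=0$. Choose a finitely generated subalgebra $\ga\subset\gg$ with $I\cap U(\ga)\neq0$, and let $A$ be the image of $U(\ga)$ in $U/I$. A non--zero element of the kernel of
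\[
\psi:\ga*\gf\to A*\C\langle Z\rangle
\]
takes its values in $I\cap\gg=0$, and so is a generalized identity. It remains to show that $\psi$ is not injective when $s:=|Z|$ is large.

Filter all these algebras by length in the generators. Let $u(t)$ and $a(t)$ be the Hilbert series of the graded algebras associated with $U(\ga)$ and $A$. Then $a(t)<u(t)$ for every $t>0$ at which $u$ converges. The Hilbert series of $U(\ga)*\C\langle Z\rangle$ and of $A*\C\langle Z\rangle$ are
\[
\frac{u(t)}{1-st\,u(t)}\qquad\text{and}\qquad\frac{a(t)}{1-st\,a(t)} .
\]
For large $s$ there is $t_0\in(0,1)$ with $st_0u(t_0)=1$. At $t_0$ the first series diverges and the second converges. If $\psi$ were injective, the Hilbert series $\sum\gamma_nt^n$ of $\ga*\gf$ would converge at $t_0$, and so would $\prod(1-t^n)^{-\gamma_n}$. By the PBW theorem this product is the first series, a contradiction.
\end{proof}

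Two questions are left open: the isomorphism problem within class (d), and the structure of the simple Lie algebras which, as in Example 3, have a generalized identity but only dense non--zero coadjoint orbits.

\end{document}
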